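\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{A nilpotent Szemer\'edi theorem in the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a dense set of prime points in a box of $\Z^d$. We show that $A$ contains the expected order of magnitude of copies of every polynomial configuration $\Phi_0(x,t),\dots,\Phi_k(x,t)$ with $\Phi_j(x,0)=x$ that fits in the box. The displacements may depend on the base point $x$, so the maps need not commute. The box may lie anywhere in $[1,N]^d$, and its sides and the range of $t$ may be as short as $N^\theta$. This extends the theorem of Cook, Magyar and Titichetrakun on homothetic copies of a simplex to the setting of Leibman's nilpotent recurrence theorem.
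\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background.}
Szemer\'edi's theorem has been extended in three stages: to homothetic copies of a finite subset of $\Z^d$ by Furstenberg and Katznelson \cite{FK}, to polynomial translations by Bergelson and Leibman \cite{BL}, and to polynomial sequences in nilpotent groups by Leibman \cite{Le}.

For dense subsets of the primes $\PP$, the linear and polynomial theorems are due to Green and Tao \cite{GT1} and to Tao and Ziegler \cite{TZ1}. For dense subsets of $\PP^d$, the first stage was reached by Cook, Magyar and Titichetrakun \cite{CMT}, by Tao and Ziegler \cite{TZ2}, and by Fox and Zhao \cite{FZ}. Towards the second, Lott, Magyar, Petridis and Pintz \cite{LMPP} treated polynomial translations under a non-degeneracy condition, and Fox and Zhao noted that the general case would follow from a conjecture of Bateman--Horn type. We know of no earlier result at the third stage, which is the subject of this paper.

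The arguments of \cite{CMT,FZ,TZ2} need a weight that is pseudo-random to an order which grows as the density of the set falls. For linear patterns one may use the primes themselves \cite{GT2,GT4,GTZ}, but for general polynomial patterns the asymptotics are unknown. A standard sieve weight can be made pseudo-random to any given order, but the density of the primes in it then falls with the order, and the argument becomes circular. We construct one weight in which the primes have positive density and which is pseudo-random to all orders.

\subsection{Main results.}
A \emph{configuration} is a family $\Phi=(\Phi_0,\dots,\Phi_k)$ of distinct maps $\Z^d\times\Z^r\to\Z^d$ with coordinates
\[
\Phi_j(x,t)_i=x_i+P_{j,i}(x,t),\qquad P_{j,i}\in\Z[x,t],\quad P_{j,i}(x,0)=0 .
\]
A \emph{copy} of $\Phi$ is a tuple $(\Phi_0(x,t),\dots,\Phi_k(x,t))$. It is \emph{non-trivial} if its points are distinct.

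\begin{thm}\label{main1}
Give each variable $x_i$ a weight $a_i>0$, and give $t$ weight zero. Let $\Phi$ be a configuration in which every monomial of $P_{j,i}$ has weight less than $a_i$. If $A\subseteq\PP^d$ has positive upper relative density along the boxes $\prod_i[1,N^{a_i}]$, then $A$ contains infinitely many non-trivial copies of $\Phi$.
\end{thm}

For example, a dense set of prime pairs in $[1,N]\times[1,N^2]$ contains a triple
\begin{equation}\label{heis}
(p,q),\quad (p+t,q),\quad (p,q+pt),\qquad t\ge1 .
\end{equation}
If the $P_{j,i}$ do not involve $x$, then all weights are allowed and there is no further condition on $\Phi$. The following case shows the connection with nilpotent groups.

\begin{cor}\label{matrices}
Let $g_1,\dots,g_k$ be upper unitriangular integer matrices. Consider the unitriangular matrices $X$ of the same size whose entries above the diagonal are all prime. Let $A$ be a set of these with positive upper relative density along the boxes $X_{ij}\le N^{j-i}$. Then $A$ contains $X,g_1^tX,\dots,g_k^tX$ for some $X$ and some $t\geq1$.
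\end{cor}

Both statements follow from a counting theorem. Put
\[
l(\Phi):=\sum_{i=1}^d\big|\{P_{0,i},\dots,P_{k,i}\}\big| ,
\]
the number of primality conditions in a typical copy. Write $[T]=\{1,\dots,T\}$. If $B\subseteq\Z^d$ is a box with side lengths $N_1,\dots,N_d$, we say that $\Phi$ \emph{fits} $(B,T)$ if $|P_{j,i}|\le N_i$ on $B\times[T]^r$ for all $i,j$.

\begin{thm}\label{main2}
Let $\Phi$ be a configuration and let $\alpha,\theta>0$. There is $\delta=\delta(\Phi,\alpha,\theta)>0$ such that the following holds for $N\ge N_0(\Phi,\alpha,\theta)$. Let $B\subseteq[N]^d$ be a box with all sides at least $N^\theta$, let $N^\theta\le T\le N$, and suppose that $\Phi$ fits $(B,T)$. If $A\subseteq B\cap\PP^d$ and $|A|\ge\alpha|B|(\log N)^{-d}$, then
\[
\big|\{(x,t)\in B\times[T]^r:\ \Phi_j(x,t)\in A\text{ for all }j\}\big|\ \ge\ \delta\,|B|\,T^r(\log N)^{-l(\Phi)} .
\]
\end{thm}

Theorem 1.2 of \cite{CMT} is the case $\Phi_j=x+tv_j$, $B=[N]^d$, $T\asymp N$. An upper bound sieve shows that the order of magnitude cannot be improved. By \cite{BHP}, the hypothesis on $|A|$ follows from positive relative density in $B\cap\PP^d$ whenever the sides of $B$ are at least $N^{0.525}$, wherever $B$ lies. The proof does not give an explicit $\delta$, and it does not reach polylogarithmic values of $T$.

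\subsection{Pseudo-random measures and the polynomial forms condition.}
From now on $N$ tends to infinity along a sequence, and \emph{fixed} means independent of $N$. Let $w\le\frac1{10}\log\log\log N$ tend to infinity sufficiently slowly, and let $W=\prod_{p\le w}p$. Fix $0<c<1$ and put
\[
\lambda(y):=\frac{\varphi(W)}{W}\,\log N\cdot\1_{\PP\cap(N^c,N]}(y).
\]
A \emph{modulus} is a number $f(W)$, where $f$ is a fixed integer polynomial with $f(0)=0$ and positive leading coefficient.

\begin{defin}
A \emph{frame of width $\sigma>0$} consists of a fixed number of independent random integers, divided into \emph{coordinates} $x_1,\dots,x_D$ and \emph{parameters}. Each is uniform on an arithmetic progression in $[-N^{O(1)},N^{O(1)}]$ of diameter $\gg N^\sigma$. For a coordinate, the progression has difference $W$ and its terms are coprime to $W$. For a parameter, the difference is a modulus. A parameter is a \emph{step} if it ranges over the multiples of a modulus in an interval $[Z,2Z]$.

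Let $X_i$ be the diameter of the range of $x_i$. A \emph{form of level $i$} is a fixed integer polynomial $x_i+P$, where $P$ involves only $x_1,\dots,x_{i-1}$ and the parameters, and
\[
P\equiv0\pmod W,\qquad P=o(X_i)
\]
throughout the frame. A \emph{motion} is a list $\gamma$ of forms of levels $1,\dots,D$, regarded as a map $x\mapsto\gamma x$ depending on the parameters.
\end{defin}

A polynomial of fixed degree which is $o(X_i)$ on a frame is also $o(X_i)$ on every fixed concentric dilate of its convex hull. It follows that the motions form a group, that a form composed with a motion is a form, and that a form remains a form when some steps are set to zero. Two distinct forms of the same level differ by a non-constant polynomial, since $W\to\infty$.

\begin{defin}
Let $\nu\geq 0$ be a function on the integers coprime to $W$, with $\nu(y)\le N^{o(1)}$ for $|y|\le N^{O(1)}$. We call $\nu$ \emph{$(\kappa,\sigma)$-pseudo-random} if
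\begin{equation}\label{pfc}
\E\,\nu(L_1)\cdots\nu(L_m)=1+o(1)
\end{equation}
for every frame of width $\sigma$ and all distinct forms $L_1,\dots,L_m$ with $m\le\kappa$. The value $\kappa=\infty$ means that $m$ may be any fixed number.
\end{defin}

\begin{thmA}[Sieve majorant, {\cite[Proposition 10.1]{TZ1}}]
For fixed finite $\kappa$ and fixed $\sigma>0$ there is a $(\kappa,\sigma)$-pseudo-random $\nu$ with $1+\lambda\ll_{\kappa,\sigma,c}\nu$.
\end{thmA}

Here $\nu=(1+\nu_0)/2$, where
\[
\nu_0(y)=\frac{\varphi(W)}W\log R\,\Big(\sum_{m\mid y}\mu(m)\chi\Big(\frac{\log m}{\log R}\Big)\Big)^2,\qquad R=N^{\min(c,\sigma)/(10\kappa)},
\]
and $\chi$ is the smooth cutoff of \cite{TZ1}. Parametrize each progression of the frame by an interval. The cited proposition gives \eqref{pfc} for $\nu_0$ provided that, modulo each prime $p>w$, each form is linear with unit coefficient in some variable, and that $\sum1/p=o(1)$ over the primes $p>w$ at which two forms have a common factor. The first condition is clear. The primes in the second divide one of the moduli, so there are $O(w/\log w)$ of them. The proposition is written with a single residue class modulo $W$, but its proof uses only that each form is coprime to $W$.

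Our main tool removes the dependence on $\kappa$ in Theorem A.

\begin{thm}\label{host}
There are a constant $C_0=C_0(c)$ and an $(\infty,c)$-pseudo-random function $\nu^*$ such that
\[
\lambda/C_0\le\nu^*\le1+\lambda .
\]
\end{thm}

\subsection{A relative recurrence theorem.}
We use Leibman's theorem in the following form.

\begin{thmB}[\cite{Le}]
Let $S_1,\dots,S_m$ be invertible measure-preserving transformations of a probability space $(\Omega,\mu)$ which generate a nilpotent group. Let $p_{j,i}$ be integer polynomials vanishing at $0$, and put $S^{(j)}(n)=S_1^{p_{j,1}(n)}\cdots S_m^{p_{j,m}(n)}$ for $0\le j\le k$. If $\mu(\Omega_1)>0$, then $\mu\big(\bigcap_jS^{(j)}(n)^{-1}\Omega_1\big)>0$ for some $n\ge1$.
\end{thmB}

For a finite set $E$ of motions, let $\nu_E$ be the product of $\nu(L)$ over the distinct forms $L$ occurring in members of $E$.

\begin{thm}\label{relative}
Let $(x,t)$ be a frame of width $2c$ whose parameters are all steps. Let $\Phi$ be a configuration whose members are motions of this frame, and let $\nu$ be $(\infty,c)$-pseudo-random. Suppose that $u:\Z^d\to[0,1]$ satisfies $\E\,u(x)\prod_i\nu(x_i)\gg1$. Then there is a fixed $n\ge1$ such that, with $E=\{\Phi_j(\cdot,nt):0\le j\le k\}$,
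\[
\limsup_{N\to\infty}\ \E\,\nu_E\prod_{\gamma\in E}u(\gamma x)>0 .
\]
\end{thm}

The proof follows the correspondence principle of \cite{TZ2}. The additional ingredient is an inequality for non-commuting motions, which allows us to discard unwanted weights.

\begin{prop}[Weighted von Neumann inequality]\label{vn}
In a frame of width $\sigma$, let $z$ be a list of steps, called \emph{active}. Let $\gamma_1,\dots,\gamma_k$ be motions, where $k\ge0$, and let $L_0,\dots,L_m$ be distinct forms. Suppose that the polynomial $L_0\circ\gamma_j^{-1}$ involves $z$ for every $j$. There is a finite $\kappa$, depending only on these polynomials, such that for every $(\kappa,\sigma/2)$-pseudo-random $\nu$,
\begin{equation}\label{vneq}
\E\ G\,\prod_{j=1}^kF_j(\gamma_jx)\ (\nu(L_0)-1)\prod_{i=1}^m\nu(L_i)=o(1).
\end{equation}
Here $G$ is any function of the parameters with $|G|\le1$, and $F_j:\Z^D\to[-1,1]$ are any functions, which may also depend on the inactive parameters.
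\end{prop}

\subsection{Sketch of the proof in dimension 2.}
The maps in \eqref{heis} generate the Heisenberg group, and the orbit of $(x,y)$ consists of the points
\[
(x+it,\ y+jxt+kt^2),\qquad i,j,k\in\Z .
\]
Theorem B finds a copy of \eqref{heis} in any dense subset of a large piece of this orbit. We therefore weight $(x,y,t)$ by $\nu^*$ at all the forms $x+it$ and $y+jxt+kt^2$ of such a piece. By Proposition \ref{vn}, each point of the piece then lies in $A$ with probability bounded below, independently of the size of the piece. Once a copy has been found, the same proposition discards all weights except the four belonging to that copy. This gives the factor $(\log N)^{-4}$.

To build $\nu^*$ we prove that $\E\,\lambda\xi\le C_0\E\,\xi+o(1)$ on short progressions, for every non-negative nilsequence $\xi$. The point is that $C_0$ does not depend on the step of $\xi$. By duality there is a function $0\le\tilde\lambda\le C_0$ which nilsequences cannot distinguish from $\lambda$, and we put $\nu^*=1+(\lambda-\tilde\lambda)/C_0$. Any irregularity of the primes in short intervals is then cancelled by the bounded part of $\nu^*$.

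\subsection{Outline of the paper.}
Section 2 constructs $\nu^*$, and Section 3 verifies the polynomial forms condition for it. Theorem \ref{relative} is proved in Section 4 and the main results in Section 5. The appendix, which is independent of Sections 2--5, contains a change of variables lemma and the proof of Proposition \ref{vn}. All functions are real valued, and implied constants may depend on fixed quantities.

\section{Construction of the measure}

\subsection{Nilsequences.}
Enumerate the nilmanifolds $G/\Gamma$ with $G$ connected and simply connected, up to isomorphism, and fix a Mal'cev basis and the associated metric on each. A \emph{nilsequence of complexity at most $m$} is a function $y\mapsto F(g^yx_0)$ on $\Z$, where $G/\Gamma$ is among the first $m$ nilmanifolds and $F:G/\Gamma\to[-m,m]$ is $m$-Lipschitz. A fixed Lipschitz function of boundedly many $s$-step nilsequences of bounded complexity is again one. Elements of $G$ have roots of all orders, so a nilsequence in the index of a progression is the restriction of a nilsequence on $\Z$ of the same complexity.

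For a progression $I$, let $\|v\|_{U^{s+1}(I)}^{2^{s+1}}$ be the average of $\prod_{\omega\in\{0,1\}^{s+1}}v(y+\omega\cdot n)$ over the cubes with all vertices in $I$.

\begin{thmC}[{\cite{GTZ}, \cite[Proposition 11.2]{GT2}}]
Let $s\ge1$ and $\eta>0$.
\begin{enumerate}
\item If $|v|\le1$ and $\|v\|_{U^{s+1}(I)}\ge\eta$, then $\E_I\,v\xi\gg_{s,\eta}1$ for some $s$-step nilsequence $\xi$ of complexity $O_{s,\eta}(1)$ with $|\xi|\le1$.
\item If $\xi$ is an $s$-step nilsequence of complexity at most $m$, then for every $v$,
\[
|\E_I\,v\xi|\le\eta\,\E_I|v|+O_{s,m,\eta}\big(\|v\|_{U^{s+1}(I)}\big).
\]
\end{enumerate}
\end{thmC}

We also need a standard Type I estimate. Let $d(m)$ denote the divisor function.

\begin{lemma}\label{typeI}
Let $\xi$ be a nilsequence of bounded complexity, and let $J=(X,X+Y]$ with $N^{c/9}\le Y\le X\le N$. There are $\log N\le M\le(\log N)^{O(1)}$ and a positive integer $\rho\le M$ with the following property. For each progression $P\subseteq J$ of diameter at most $Y/M^2$ and difference divisible by $\rho$, there is a number $\xi_P$ such that
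\[
\sum_{y\in P}S(y)(\xi(y)-\xi_P)\ll\frac1M\sum_{y\in P}|S(y)|+\frac Y{M^7}
\]
whenever $S(y)=\sum_{m\mid y,\ m\le\sqrt Y}a_m$ with $|a_m|\le d(m)^2$.
\end{lemma}

\begin{proof}
Let $K$ be a large constant. The factorization theorem \cite[Theorem 1.19]{GT3}, in the form derived in \cite[Section 2]{GT4}, gives $M$ and $\rho$ such that on each $P$
\[
\xi(y)=F_P(g_P(y)\Gamma_P)+O(1/M).
\]
Here $G_P/\Gamma_P$ is a filtered nilmanifold of bounded degree and dimension with an $M^{O(1)}$-rational basis, and $F_P$ has Lipschitz norm $M^{O(1)}$. These two exponents do not depend on $K$. The polynomial orbit $(g_P(y)\Gamma_P)_{y\in J}$ is totally $M^{-K}$-equidistributed.

Put $\xi_P=\int F_P$, and suppose that $|\sum_{y\in P}S(y)(F_P(g_P(y)\Gamma_P)-\xi_P)|\ge YM^{-7}$. The Type I inverse theorem \cite[Theorem 4.2(i)]{MSTT} gives two alternatives. The first is $Y\le M^{O(1)}\sqrt Y$, which is false. The second is that some non-trivial horizontal character $\psi$ of size $M^{O(1)}$ has $\|\psi\circ g_P\|_{C^\infty(J)}\le M^{O(1)}$. Then $\psi\circ g_P$ is nearly constant on an interval of length $YM^{-O(1)}$. This contradicts total equidistribution if $K$ is large enough.
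\end{proof}

\subsection{A Brun--Titchmarsh inequality for nilsequences.}
Choose a multiple $q^*\le W^{\log w}$ of $W$ such that every modulus divides $q^*$ for large $N$. For instance, multiply together a slowly growing number of the moduli. Then $q^*\le\log N$, and $q^*$ has $O(w)$ prime factors exceeding $w$. Hence
\begin{equation}\label{qstar}
q^*/\varphi(q^*)\ll W/\varphi(W)
\end{equation}
with an absolute constant. Partition $\Z$ into progressions of difference $q^*$ and length $\lfloor N^{c/8}\rfloor$, which we call \emph{cells}.

\begin{lemma}\label{BT}
There is $C_0=C_0(c)\ge1$ such that, for every fixed $m$,
\[
\E_I\,\lambda\xi\le C_0\,\E_I\,\xi+o(1)
\]
uniformly over cells $I$ and nilsequences $\xi\ge0$ of complexity at most $m$.
\end{lemma}

\begin{proof}
We may assume that $I$ meets $(N^c,N]$. Then $I$ lies in an interval $J$ as in Lemma \ref{typeI}, with $Y=q^*|I|$. Take $M$ and $\rho$ from that lemma. Put $Q=q^*\rho$, and let $\rho'$ be the product of the primes which divide $\rho$ but not $q^*$. Cut $I$ into progressions $P$ of difference $Q$ and diameter between $Y/(3M^2)$ and $Y/M^2$. Each has at least $YM^{-5}$ terms.

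Let $S(y)=(\sum_{n\mid y}s_n)^2$ be Selberg's sieve weight, with $s_n$ supported on the squarefree $n\le Y^{1/10}$ coprime to $Q$. Thus $s_1=1$, $|s_n|\le1$, and
\[
\E_P\,S\ll\frac{Q}{\varphi(Q)\log Y}
\]
with an absolute constant. Lemma \ref{typeI} with the weight $1$ gives $\xi_P=\E_P\,\xi+O(1/M)$. With the weight $S$ it then gives
\[
\E_P\,S\xi=\big(\E_P\,\xi+O(1/M)\big)\,\E_P\,S+O(M^{-2}).
\]
Since $S=1$ on the support of $\lambda$, it follows from \eqref{qstar} that
\[
\E_P\,\lambda\xi\le C_0\,\frac{\rho'}{\varphi(\rho')}\,\E_P\,\xi+o(1),
\]
where $C_0$ depends only on $c$. The left side vanishes unless the terms of $P$ are coprime to $\rho'$. Therefore
\[
\E_I\,\lambda\xi\le C_0\,\E_I\,\lambda'\xi+o(1),\qquad\text{where}\quad\lambda'(y):=\frac{\rho'}{\varphi(\rho')}\1_{(y,\rho')=1}.
\]
The number $\rho'\le M$ is coprime to $q^*$, so its prime factors exceed $w$. Modulo each of them the vertices of a random cube are pairwise independent. By the Chinese remainder theorem, the product of $\lambda'$ over any set of vertices of a random cube in $I$ has mean
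\[
\prod_{p\mid\rho'}(1+O(p^{-2}))+o(1)=1+o(1).
\]
Thus $\|\lambda'-1\|_{U^{s+1}(I)}=o(1)$ for each fixed $s$. Theorem C(2) now gives $\E_I\,\lambda'\xi=\E_I\,\xi+o(1)$.
\end{proof}

\subsection{The measure $\nu^*$.}
We next use the duality argument of Gowers \cite{Go} and of Reingold, Trevisan, Tulsiani and Vadhan \cite{RTTV}. Put $H=\lfloor N^{c/4}\rfloor$.

\begin{prop}\label{orth}
There is a function $\nu^*$ with $\lambda/C_0\le\nu^*\le1+\lambda$ such that, for every modulus $q$ and every fixed $m$,
\[
\E_I\,(\nu^*-1)\xi=o(1)
\]
uniformly over progressions $I$ of difference $q$ and length $H$ and nilsequences $\xi$ of complexity at most $m$.
\end{prop}

\begin{proof}
Fix $m$ and let $I$ be a cell. Let $\zeta$ be a convex combination of nilsequences of complexity at most $m$. Let $\zeta'$ be the mean of $n$ independent samples from this combination, with $n$ fixed. Its positive part $\zeta'_+$ is a nilsequence of bounded complexity, and the expected value of $\E_I|\zeta'-\zeta|$ is at most $m/\sqrt n$. Apply Lemma \ref{BT} to $\zeta'_+$ and average over the samples. Taking $n$ and then $N$ large in terms of $m$, we obtain
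\[
\E_I\,\lambda\zeta\le C_0\,\E_I\,\zeta_++\frac1m=\max_{0\le f\le C_0}\E_I\,f\zeta+\frac1m .
\]
The set of functions $\zeta$ is convex and symmetric. By the minimax theorem there is $\tilde\lambda:I\to[0,C_0]$ with $|\E_I(\lambda-\tilde\lambda)\zeta|\le1/m$ for all such $\zeta$.

The threshold for $N$ does not depend on the cell. We may therefore let $m\to\infty$ slowly, define $\tilde\lambda$ on every cell, and put $\nu^*=1+(\lambda-\tilde\lambda)/C_0$. The pointwise bounds are immediate. Since $q\mid q^*$, a progression of difference $q$ and length $H$ is a union of cells and $O(q^*N^{c/8})$ further points, which contribute $o(1)$.
\end{proof}

\section{The polynomial forms condition}

\subsection{Averages of bounded functions.}
Given a modulus $q$ and an offset $b\in[H]$, the \emph{blocks} are the intersections of the residue classes modulo $q$ with the intervals $(q(b+jH),\,q(b+jH+H)]$, $j\in\Z$. Write $I(y)$ for the block containing $y$.

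The next lemma is Bergelson's PET induction \cite{Be}. We need the fact that only leading coefficients affect the outcome. Much finer results of this kind are proved in \cite{KKL}.

\begin{lemma}\label{pet}
Let $y$ be a coordinate whose range has diameter $X\gg N^c$. Let $z$ range over the multiples of a modulus $q_0$ in $[N^{c/2},2N^{c/2}]$. Let $P_1,\dots,P_m\in\Z[z]$ be non-constant, with fixed degrees and fixed leading coefficients. The lower coefficients are arbitrary, subject to $P_j\equiv0\pmod W$ and $P_j=o(X)$ on the range of $z$.

There is $s\ge1$, depending only on $m$ and the degrees, with the following property. For each fixed $\eta>0$ there are a modulus $q$ and a fixed $\eta'>0$, independent of the lower coefficients, such that if $|G|,|e|,|u_j|\le1$ and
\[
\Big|\E_{y,z}\,G(z)\,e(y)\prod_{j=1}^mu_j(y+P_j(z))\Big|\ge\eta ,
\]
then $\E_y\|e\|_{U^{s+1}(I(y))}\ge\eta'$ for large $N$ and every offset.
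\end{lemma}

\begin{proof}
We may assume $m\ge1$. Call a non-zero integer \emph{tame} if it is the value at $W$ of a member of a finite list of integer polynomials. The list may depend on $\eta$ and grow at each stage, but it does not depend on $N$ or on the lower coefficients.

We consider averages of the above shape with $P_j=Q_j-Q_0$, where
\begin{enumerate}
\item[(i)] all of $Q_0,\dots,Q_m$ are non-constant, and $Q_0$ has the largest degree;
\item[(ii)] for $j\ge1$, the difference $Q_j-Q_0$ is non-constant with tame leading coefficient.
\end{enumerate}
Initially take $Q_0=z^a$ and $Q_j=z^a+P_j$, where $a=1+\max_j\deg P_j$.

Choose $j_0\ge1$ with $\deg Q_{j_0}$ least. If all degrees are equal, choose $j_0$ to maximize $\deg(Q_0-Q_{j_0})$. Put $R_j=Q_j-Q_{j_0}$. Then $R_0$ has the largest degree $n$ among the $R_j$, and its leading coefficient $\beta$ is tame. If $n=1$, stop.

Otherwise translate $y$ so that the functions are evaluated at the points $y+R_j(z)$. Apply van der Corput's inequality in $z$ to remove the functions for which $R_j$ is constant. We obtain an average of size $\gg_\eta1$ for the family
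\[
R_j(z+h),\quad R_j(z)\qquad(R_j\text{ non-constant}).
\]
Here $h=O_\eta(q_0)$ is a multiple of $q_0$, which can be chosen to avoid any $m+1$ given values. Take $R_0(z+h)$ as the new $Q_0$. Condition (i) is clear, and so is (ii) for the differences $R_0(z+h)-R_j(z+h)$. For the others write
\[
R_0(z+h)-R_j(z)=\big(R_0(z+h)-R_0(z)\big)+\big(R_0(z)-R_j(z)\big).
\]
For $h\neq0$ the first bracket has leading term $n\beta hz^{n-1}$. The second is zero, or non-constant with tame leading coefficient. We exclude $h=0$ and the at most $m$ values of $h$ for which two leading terms cancel. Then (ii) holds.

Record the number of distinct leading coefficients in each degree. This vector decreases lexicographically, from the highest degree, at each stage, while the family at most doubles in size. As usual, the number of stages is therefore bounded in terms of $m$ and the degrees. At the end we have
\[
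\Big|\E_{y,z}\,G'(z)\,e(y)\prod_{j=1}^su'_j(y+\ell_jz)\Big|\gg_\eta1
\]
with tame $\ell_j$ and $|G'|,|u_j'|\le1$. By inserting factors equal to $1$ we may take $s$ to depend only on $m$ and the degrees.

Let $q$ be $q_0$ times the product of the absolute values of all tame numbers. For $n_0,\dots,n_s\in[H]$ substitute
\[
y\mapsto y+q(n_0+\dots+n_s),\qquad z\mapsto z-\sum_{j=1}^s qn_j/\ell_j .
\]
This changes the average by $o(1)$. Now the factor $G'$ is independent of $n_0$, and the factor $u'_j$ is independent of $n_j$. Fix $y,z$ and average over the $n_j$. Embed the $n_j$ in a cyclic group of order $\asymp_s H$, absorb their cutoffs into the bounded factors, and apply the Cauchy--Schwarz inequality $s+1$ times. The average is $\ll_s\sum_I\|e\|_{U^{s+1}(I)}$, where $I$ runs over the at most $s+2$ blocks meeting $y+q[(s+1)H]$. Averaging over $y$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{host}.}
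Take $\nu^*$ from Proposition \ref{orth} and put $f_0=\nu^*-1$. By induction on the number of forms, it suffices to prove that
\[
\Lambda:=\E\,f_0(L_0)\prod_{L\in\mathcal L}\nu^*(L)=o(1)
\]
in a frame of width $c$, where $L_0\notin\mathcal L$ and no form in $\mathcal L$ has higher level than $L_0$. Suppose instead that $|\Lambda|\gg1$ along a subsequence.

Let $y$ be the coordinate at the level of $L_0$. Discard the later coordinates, and let $\tau$ list the earlier coordinates and the parameters. The forms of top level are $L_0=y+P_0,\ y+P_1,\dots,y+P_m$. Let $\mathcal L'$ be the set of the other forms, which are polynomials in $\tau$.

Choose a fixed integer vector $a$ at which the top homogeneous parts of all $P_i-P_j$ ($i\ne j$) and all $L\in\mathcal L'$ are non-zero. Let $q_0$ be the product of the differences of all the progressions in the frame, and let $z$ be a new step as in Lemma \ref{pet}. The substitution $\tau\mapsto\tau+za$ changes $\Lambda$ by at most $N^{-c/2+o(1)}$. We keep the same names for the resulting forms. Now each $L\in\mathcal L'$ involves $z$. Each $P_i-P_j$ with $i\neq j$ is a non-constant polynomial in $z$ whose leading coefficient is a fixed integer.

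Let $s$ be given by Lemma \ref{pet} for the polynomials $P_j-P_0$. By Theorem A, choose a $(\kappa,c/8)$-pseudo-random $\nu\gg1+\lambda$, with $\kappa$ large enough for the finitely many systems of polynomials below. In particular $1$, $\nu^*$ and $|f_0|$ are all $O(\nu)$. The first two steps use the densification method of Conlon, Fox and Zhao \cite{CFZ}; compare \cite{TZ3}.

\smallskip
\emph{1. Removing the lower levels.} Put $f_j=\nu^*$ for $1\le j\le m$, and let
\[
U(\tau,z)=\E_y\prod_{j=0}^mf_j(y+P_j).
\]
By the Cauchy--Schwarz inequality, $\E\,U^2\prod_{L\in\mathcal L'}\nu(L)\gg1$. Expand $U^2$ using two coordinates $y,y'$, and write $f_j=(f_j/\nu)\nu$. Let $\gamma_j$ be the motion which adds $P_j$ to both $y$ and $y'$ and fixes the earlier coordinates. For $L\in\mathcal L'$, the form $L\circ\gamma_j^{-1}=L$ involves $z$. So Proposition \ref{vn} replaces the factors $\nu(L)$ by $1$, one at a time, and $\E\,U^2\gg1$.

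By \eqref{pfc} we have $\E\,U^4\ll1$, so H\"older's inequality gives $\E|U|\gg1$. With $G=\operatorname{sgn}U$ this reads
\begin{equation}\label{dens}
\Big|\E\,G(\tau,z)\prod_{j=0}^mf_j(y+P_j)\Big|\gg1 .
\end{equation}
From now on all the variables in $\tau$ are regarded as inactive parameters.

\smallskip
\emph{2. Passing to bounded functions.} We replace $f_1,\dots,f_m$ in turn by functions bounded by $1$, which may depend on $\tau$, while preserving \eqref{dens}. To replace $f_j$, put
\[
V(\tau,y)=\E_z\,G(\tau,z)\prod_{i\ne j}f_i(y+P_i-P_j).
\]
By Lemma \ref{change}, $|\E f_j(y)V|\gg1$, and hence $\E\,\nu(y)V^2\gg1$. Expand $V^2$ using two active steps $z,z'$. Proposition \ref{vn}, with distinguished form $y$, gives $\E\,V^2\gg1$. Also $\E\,V^4\ll1$ by \eqref{pfc}. Thus $\E|V|\gg1$, and we may replace $f_j$ by $\operatorname{sgn}V$.

After all the replacements we have, for a fixed $\eta_0>0$,
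\begin{equation}\label{dual}
|\E\,f_0(y)D(\tau,y)|\ge\eta_0,\qquad D(\tau,y):=\E_z\,G(\tau,z)\prod_{j=1}^mu_j(\tau,y+P_j-P_0),
\end{equation}
where $|u_j|\le1$.

\smallskip
\emph{3. Approximating $D$ by nilsequences.} Fix a small $\eta>0$ and take $q$ from Lemma \ref{pet}. Let the offset $b$ be uniform in $[H]$. Norms and inner products below are taken over $(\tau,b,y)$. Blocks that cross an end of the range of $y$ always contribute $o(1)$.

Let $\mathcal V_n$ be the set of functions which, for each $(\tau,b)$, agree on each block with some $s$-step nilsequence of complexity at most $n$. Pass to a subsequence on which $\operatorname{dist}(D,\mathcal V_n)$ converges for every $n$, and let $\Delta$ be the infimum of these limits. Given a fixed $\eps>0$, choose a fixed $n$ and $\Xi\in\mathcal V_n$ such that $e=D-\Xi$ satisfies $\|e\|_2^2\le\Delta^2+\eps^2+o(1)$. By truncation we may assume $|\Xi|\le1$.

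If $n'$ is fixed and $\Xi'\in\mathcal V_{n'}$ has $|\Xi'|\le1$, then $\|e\pm\eps\Xi'\|_2^2\ge\Delta^2-o(1)$. Hence
\begin{equation}\label{nearorth}
|\langle e,\Xi'\rangle|\le\eps+o(1).
\end{equation}
Suppose that $|\langle e,D\rangle|\ge4\eta$. Then Lemma \ref{pet} applies to $e/2$ for a proportion at least $\eta$ of the pairs $(\tau,b)$. Using Theorem C(1) on each block where the Gowers norm is large, we find $\Xi'$ as above with $\langle e,\Xi'\rangle\gg_\eta1$. This contradicts \eqref{nearorth} if $\eps$ is small enough in terms of $\eta$. For such $\eps\le\eta$ we conclude that
\begin{equation}\label{small}
\|e\|_2^2=\langle e,D\rangle-\langle e,\Xi\rangle\le5\eta+o(1).
\end{equation}

\smallskip
\emph{4. The error under the weight $\nu$.} We claim that $\E\,(\nu(y)-1)e^2=o(1)$. Write $e^2=D^2-2D\Xi+\Xi^2$. The term $D^2$ contributes $o(1)$ by Proposition \ref{vn}, as in Step 2. By Theorem C(2), the other two terms contribute $o(1)$ provided that
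\[
\E_{\tau,b,y}\,\|v\|_{U^{s+1}(I(y))}^{2^{s+1}}=o(1)\qquad\text{for }v=\nu-1\text{ and }v=(\nu-1)D .
\]
The probability over $b$ that a cube lies in one block depends only on its edges. So, up to $o(1)$, the left side equals
\[
\E_{\tau,y,h}\ G_1(h)\prod_{\omega\in\{0,1\}^{s+1}}v(\tau,y+\omega\cdot h),
\]
where $G_1=O_s(1)$ and each $h_i$ ranges over the multiples of $q$ in $[-qH,qH]$. Expand each factor $D$ with its own active step, and multiply out the factors $\nu-1$ with $\omega\ne0$. Each resulting term is $o(1)$ by Proposition \ref{vn}, with distinguished form $y$, in a frame of width $c/4$. The polynomials here do not depend on $q$, so $\kappa$ and $\nu$ do not depend on $\eta$. This proves the claim.

Finally, $\langle f_0,\Xi\rangle=o(1)$ by Proposition \ref{orth}. By the claim and \eqref{small},
\[
|\langle f_0,e\rangle|^2\ll\E\,\nu(y)e^2\le5\eta+o(1),
\]
with an implied constant independent of $\eta$. For small $\eta$ this contradicts \eqref{dual}. \qed

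\section{The correspondence principle}

In this section we prove Theorem \ref{relative}.

\subsection{The group.}
Let $P_{j,i,a}$ be the part of $P_{j,i}$ which is homogeneous of degree $a\ge1$ in $t$. Let $g_{j,i,a}$ add $P_{j,i,a}$ to $x_i$ and fix the other coordinates. This is a motion. Indeed $P_{j,i,a}$ is divisible by $W$ on the frame, and it is a fixed linear combination of $P_{j,i}(x,t),P_{j,i}(x,2t),\dots$, so it is $o(X_i)$. Let $\G$ be the group generated by these finitely many polynomial maps. It does not depend on $N$, and all its members become the identity at $t=0$.

Give $t$ weight zero. Choose positive weights for $x_1,\dots,x_d$ in turn, so that each monomial of each $P_{j,i}$ has smaller weight than $x_i$. Consider the polynomials in $x$ over $\mathbb Q(t)$ whose weight is at most the largest weight of a variable. Substitution gives a faithful action of $\G$ on this finite-dimensional space, and the action is unitriangular when the monomials are ordered by weight. Hence $\G$ is nilpotent. Moreover
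\begin{equation}\label{polyseq}
\Phi_j(\cdot,nt)=\Big(\prod_ag_{j,1,a}^{\,n^a}\Big)\circ\dots\circ\Big(\prod_ag_{j,d,a}^{\,n^a}\Big).
\end{equation}

\subsection{The measure-preserving system.}
Put $u_1=u$ and $u_0=1-u$. For finite $E\subseteq\G$ and $\omega\in\{0,1\}^E$, define
\[
\mu_E(\omega)=\lim_{N\to\infty}\E\,\nu_E\prod_{\gamma\in E}u_{\omega_\gamma}(\gamma x),
\]
along a subsequence on which all these countably many limits exist. By \eqref{pfc}, $\mu_E$ is a probability measure.

Let $E\subseteq E'$. The marginal of $\mu_{E'}$ on $\{0,1\}^E$ is given by the same formula with $\nu_{E'}$ in place of $\nu_E$. Let $L$ be a form of level $i$ which occurs in $E'$ but not in $E$, and let $\gamma\in E$. Then $L\circ\gamma^{-1}$ is not the polynomial $x_i$, but it becomes $x_i$ at $t=0$. So it involves $t$. Proposition \ref{vn}, with all of $t$ active, therefore removes the extra weights one at a time. Thus the marginal is $\mu_E$.

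By Kolmogorov's theorem the $\mu_E$ are the marginals of a probability measure $\mu$ on $\Omega=\{0,1\}^{\G}$. The group acts on $\Omega$ by $(S_g\omega)_\gamma=\omega_{\gamma g}$. Since $\nu_{Eg}(x,t)=\nu_E(gx,t)$, Lemma \ref{change} shows that $S_g$ preserves $\mu$.

The set $\Omega_1=\{\omega:\omega_{\mathrm{id}}=1\}$ has positive measure by hypothesis, and $S_g^{-1}\Omega_1=\{\omega:\omega_g=1\}$. By \eqref{polyseq} and Theorem B there is $n\ge1$ such that $\mu_E(1,\dots,1)>0$ for $E=\{\Phi_j(\cdot,nt):0\le j\le k\}$. This proves Theorem \ref{relative}. \qed

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose that the theorem fails. Then there are examples $(B,T,A)$ with $N\to\infty$ in which the number of pairs $(x,t)$ is at most
\begin{equation}\label{few}
\delta_N|B|T^r(\log N)^{-l(\Phi)},\qquad\delta_N\to0 .
\end{equation}
Take $c=\theta/4$, and let $w$ grow so slowly that $\delta_NW^{d+r}w^r\to0$. After passing to a subsequence and renumbering the coordinates, we may assume $N_1\le\dots\le N_d$.

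Expand $P_{j,i}$ in powers of $t$ and $x-x^0$, where $x^0$ is a corner of $B$. Since $\Phi$ fits $(B,T)$, the equivalence of norms on polynomials of fixed degree shows that each term is $O(N_i)$ on $B\times[T]^r$. Each term has an integer coefficient and contains a component of $t$. This has two consequences. First, if $P_{j,i}$ involves $x_{i'}$, then $TN_{i'}\ll N_i$, and so $i'<i$. Second, $P_{j,i}=O(N_i/w)$ when the components of $t$ are at most $2T/w$.

Only $O(|B|N^{c-\theta})$ points of $B$ have a coordinate at most $N^c$. By the pigeonhole principle, some class $\mathbf b+W\Z^d$, with all $b_i$ coprime to $W$, contains $\gg|B|(\varphi(W)\log N)^{-d}$ of the other points of $A$. Let $x$ be uniform on the part of this class in $B$. Then
\[
\E\,\1_A(x)\prod_{i=1}^d\lambda(x_i)\gg1 .
\]
Let each component of $t$ be uniform on the multiples of $W$ in $[T/w,2T/w]$. Then $(x,t)$ is a frame of width $2c$, and by the previous paragraph every $\Phi_j$ is a motion.

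Take $\nu^*$ from Theorem \ref{host} and put
\[
u(x)=\1_A(x)\prod_{i=1}^d\frac{\lambda(x_i)}{C_0\,\nu^*(x_i)}\in[0,1],
\]
with $0/0=0$. Theorem \ref{relative} applies to $\nu^*$ and $u$, and gives a fixed $n\ge1$. The weight $\nu^*_E$ in its conclusion has exactly $l(\Phi)$ factors, each at most $1+\log N$. So for infinitely many $N$ there are
\[
\gg\frac{|B|\,T^r}{W^{d+r}w^r}\,(\log N)^{-l(\Phi)}
\]
pairs $(x,t)$ in the frame with $\Phi_j(x,nt)\in A$ for all $j$. Since $nt\in[T]^r$ for large $N$, this contradicts \eqref{few}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} and Corollary \ref{matrices}]
By the hypothesis on weights, $\Phi$ fits $(\prod_i[1,N^{a_i}],\lfloor N^\eps\rfloor)$ for a small fixed $\eps>0$ and all large $N$. By Chebyshev's estimate, Theorem \ref{main2} applies along a sequence of these boxes, with $N^{\max a_i}$ in place of $N$. The pairs $(x,t)$ giving trivial copies lie on a fixed hypersurface, so their proportion is at most a negative power of $N$. Hence non-trivial copies exist. Deleting finitely many points of $A$ does not change the hypothesis, so there are infinitely many.

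For the corollary, give $X_{ij}$ weight $j-i$. Replace $t$ by a fixed multiple, so that the entries of each $g_m^t$ are integer polynomials in $t$. The $(i,j)$ entry of $g_m^tX-X$ vanishes at $t=0$, and it is affine in the entries $X_{i'j}$ with $i<i'<j$. The argument above applies after repeated maps are discarded, and it gives $t\geq1$.
\end{proof}

\appendix
\section{The weighted von Neumann inequality}

\begin{lemma}\label{change}
Let $\nu$ be $(\kappa,\sigma)$-pseudo-random. In a frame $(x,t)$ of width $\sigma$, let $\gamma$ be a motion, and suppose that $|V(x,t)|\ll\prod_{i=1}^m\nu(L_i)$ for distinct forms $L_i$, where $m\le\kappa$. Then $\E\,V(\gamma x,t)=\E\,V(x,t)+o(1)$.
\end{lemma}

\begin{proof}
For each $t$, the map $\gamma$ permutes the coset of $W\Z^D$ containing $x$. Both $\gamma$ and $\gamma^{-1}$ move the $i$-th coordinate by $o(X_i)$. So for any fixed $\eta>0$, the range of $x$ and its image differ only within $2D$ slabs of relative thickness $\eta$ along the faces. Each slab gives a frame, and by \eqref{pfc} it contributes $O(\eta)$.
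\end{proof}

\begin{proof}[Proof of Proposition \ref{vn}]
We run the PET induction for nilpotent groups \cite{Be,Le} while keeping track of the weights. For the induction we allow the inactive parameters to have ranges of diameter only $\gg N^{\sigma/2}$.

If $k=0$, apply the Cauchy--Schwarz inequality in the parameters. This removes $G$ and doubles the coordinates. The result is an alternating sum of four terms, each $1+o(1)$ by \eqref{pfc}.

Let $k\ge1$, and write $\gamma(z)$ to display the dependence on the active steps. We \emph{normalize} $\gamma_j$ by replacing it with $\gamma_j(0)^{-1}\gamma_j(z)$ and absorbing $\gamma_j(0)$ into $F_j$. This preserves the hypothesis on $L_0$.

A normalized motion other than the identity has a \emph{type} $(i,a)$. Here $x_i$ is the first coordinate that it moves, and $a\ge1$ is the degree in $z$ of the displacement of $x_i$. Its \emph{leading part} is the part of that displacement which is homogeneous of degree $a$ in $z$. We call $(i,a)$ heavier than $(i',a')$ if $i<i'$, or if $i=i'$ and $a>a'$. The identity has a type of its own, lighter than all others, with one leading part. The \emph{weight} of a family records the number of distinct leading parts of each type. Weights are compared lexicographically, starting from the heaviest type. This is a well-ordering, and we induct on it.

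Suppose that $\gamma_1$ has the lightest type present. By Lemma \ref{change} we may replace $x$ by $\gamma_1^{-1}x$. The motions become $\tilde\gamma_j=\gamma_j\gamma_1^{-1}$, and the forms become the distinct forms $\tilde L_i=L_i\circ\gamma_1^{-1}$.

Write the integrand as $V_0V_1(z)$. Here $V_0$ collects the factors $F_j$ with $\gamma_j=\gamma_1$ and the weights whose forms $\tilde L_i$ do not involve $z$. Let $\mathcal W$ be the product of these weights, so that $|V_0|\le\mathcal W$ and $\E\,\mathcal W=1+o(1)$. By hypothesis, the factor $\nu(\tilde L_0)-1$ belongs to $V_1$.

Let $h,h'$ be new lists of inactive steps in $[N^{\sigma/2},2N^{\sigma/2}]$, with the same moduli as $z$. Replacing $z$ by $z+h$ changes the average by at most $N^{-\sigma/2+o(1)}$. By the Cauchy--Schwarz inequality, it therefore suffices to show that
\[
\E\ \mathcal W\,V_1(z+h)\,V_1(z+h')=o(1).
\]
Multiply out the factor $\nu(\tilde L_0(z+h'))-1$. We get two averages of the shape \eqref{vneq}, with distinguished form $\tilde L_0(z+h)$ and with motions
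\begin{equation}\label{newfamily}
\tilde\gamma_j(z+h),\quad\tilde\gamma_j(z+h')\qquad(\gamma_j\ne\gamma_1).
\end{equation}
Three things remain to be checked.

\emph{The forms are distinct.} Setting $h=h'=0$ shows that two equal forms must be the two copies of one $\tilde L_i$. These copies differ, because only forms involving $z$ were doubled.

\emph{The hypothesis persists.} Compose $\tilde L_0(z+h)$ with the inverse of either motion in \eqref{newfamily}, and set $h=h'=0$. The result is $L_0\circ\gamma_j^{-1}$, which involves $z$.

\emph{The weight decreases.} Suppose that $\tilde\gamma_j$ first moves $x_i$, by $P(z)$. Then the normalization of $\tilde\gamma_j(z+h)$ first moves $x_i$, by $P(z+h)-P(h)$. So both copies have the same type and leading part as $\tilde\gamma_j$. If $\gamma_1$ is the identity, then its type disappears and nothing else changes.

Otherwise let $\gamma_j$ have type $(i,a)$. Both $\gamma_j$ and $\gamma_1$ fix $x_1,\dots,x_{i-1}$, so $\tilde\gamma_j$ displaces $x_i$ by the difference of their displacements. If $\gamma_j$ is heavier than $\gamma_1$, its type and leading part are unchanged. If the types agree, the leading part of $\gamma_1$ is subtracted from that of $\gamma_j$, and the motions with the same leading part as $\gamma_1$ become lighter. Thus the count falls by one at the type of $\gamma_1$ and is unchanged at all heavier types.

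This closes the induction. The procedure depends only on the polynomials, so it uses \eqref{pfc} for a bounded number $\kappa$ of forms.
\end{proof}

\end{document}
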